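\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1.4in]{geometry}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}

\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}
\newcommand{\ov}{\overline}
\newcommand{\md}{\,\mathrm{d}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\odd}{\mathrm{odd}}

\begin{document}

\title{Distinct zeros of $L$-functions in short intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11M06, 11M26, 11M41}
\keywords{Riemann zeta-function, Dirichlet $L$-functions, distinct zeros, short intervals, explicit formula}

\begin{abstract}
We show unconditionally that the Riemann zeta-function has at least $(1-o(1))\frac{H}{2\pi}\log(H\log^2T)$ distinct zeros with ordinates in $(T,T+H)$ whenever $H\to\infty$ and $H=T^{o(1)}$. Thus the bound for the multiplicity of a zero that Goldston and Gonek deduced from the Riemann hypothesis holds without it, with the same constant, on average over every interval of unbounded length. We also prove that a positive proportion of the zeros in $(T,T+T^\theta)$ are distinct, for every $\theta>0$. The estimates hold uniformly for Dirichlet $L$-functions and extend to cuspidal automorphic $L$-functions.
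\end{abstract}

\maketitle

\section{Introduction and statement of results}

We ask how many different zeros an $L$-function must have in a prescribed short range of heights. Let $\chi$ be a primitive Dirichlet character modulo $q\geq 1$, so that $L(s,\chi)=\zeta(s)$ when $q=1$. For $T\in\mathbb{R}$ and $H>0$, consider the zeros $\rho=\beta+i\gamma$ of $L(s,\chi)$ with
\[
0<\beta<1,\qquad T<\gamma<T+H.
\]
Let $N(T,H,\chi)$ count them with multiplicity, and let $N_d(T,H,\chi)$ count them without multiplicity. We drop $\chi$ from the notation when $q=1$, and we put
\[
Q=q(|T|+H+3),\qquad \LL=\log Q,\qquad \ell=\log\log Q.
\]
By the Riemann--von Mangoldt formula, uniformly in $q$ and $T$,
\begin{equation}\label{RvM}
N(T,H,\chi)=(1+o(1))\frac{H\LL}{2\pi}\qquad (H\to\infty).
\end{equation}
All the zeros are expected to be simple, in which case $N_d=N$.

\subsection{Multiplicities and very short intervals}
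The multiplicity $m(\rho)$ of a zero of $\zeta(s)$ is $O(\log|\gamma|)$. For zeros near the critical line no smaller order is known unconditionally; see Ivi\'c \cite{Ivic} and Karatsuba \cite{Kar06} for this problem. Under the Riemann hypothesis (RH), Goldston and Gonek \cite{GG} proved that
\begin{equation}\label{GG mult}
m(\rho)\leq\left(\frac12+o(1)\right)\frac{\log|\gamma|}{\log\log|\gamma|},
\end{equation}
and Carneiro, Chandee and Milinovich \cite{CCM} treated other $L$-functions in the same conditional setting. Hence RH gives, for $1\leq H\leq T$,
\begin{equation}\label{GG distinct}
N_d(T,H)\geq\left(\frac1\pi-o(1)\right)H\log\log T.
\end{equation}
The proof of \eqref{GG mult} discards from the explicit formula all zeros but one. This is legitimate only because the test function is non-negative on the critical line.

Without RH, Littlewood \cite{Lit} showed that $N_d(T,H)\geq1$ for large $T$ when $H=A/\log\log\log T$ and $A$ is a suitable constant. Siegel \cite{Sie} proved an analogue for Dirichlet $L$-functions, Hall and Hayman \cite{HH} showed that any $A>\pi/2$ is admissible, and Zhao \cite{Zhao} extended these gap theorems to general $L$-functions. Hall \cite{Hall} proposed counting the distinct zeros in a short interval as a more accessible form of the multiplicity problem. Unconditional lower bounds for regions of bounded size were obtained in \cite{Hall, HH} by function-theoretic methods.

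\subsection{Intervals of length $T^\theta$}
For longer intervals one hopes for a positive proportion, that is,
\begin{equation}\label{positive proportion}
N_d(T,T^\theta)\gg_\theta N(T,T^\theta).
\end{equation}
This follows from Selberg's theorem on zeros of odd order \cite{Sel} when $\theta>1/2$, and from Karatsuba's \cite{Kar84} when $\theta>27/82$. Both proofs rest on mollified mean values over the interval, which are not available for small $\theta$.

A second route is Montgomery's pair correlation method \cite{Mon73, Mon75}, whose arithmetic side was established without RH in \cite{BGST}. Alp\"oge and Furman \cite{AF} recently made its conclusions unconditional by studying the rank and inertia of Weil's Hermitian form. They showed in particular that more than $83.6\%$ of the zeros up to height $T$ are distinct. Lamzouri \cite{Lam} gave another proof, which Wang \cite{Wang} carried over to short intervals. The inequality for distinct zeros in these arguments has the shape
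\begin{equation}\label{three halves}
N_d\geq\tfrac12(3N-E),
\end{equation}
where $E$ is a pair correlation sum. In an interval of length $T^\theta$ the value obtained for $E$ is asymptotically at least $N/\theta$, so \eqref{three halves} is vacuous for $\theta\leq1/3$. To our knowledge, \eqref{positive proportion} has remained open for small $\theta$.

\subsection{Statement of results}
We prove \eqref{positive proportion} for every $\theta>0$, and we remove RH from \eqref{GG distinct} whenever $H\to\infty$. Both statements follow from a single estimate. For $0<\theta\leq1$ let
\[
C(\theta)=\frac{\theta^2}{2}+\frac{\theta}{\sqrt2}\cot\frac{\theta}{\sqrt2}.
\]
The Taylor series of $x\cot x$ shows that $1\leq C(\theta)\leq1+\theta^2/3$.

\begin{theorem}\label{theorem main}
Put $\theta=\log H/\log Q$. As $H\to\infty$, uniformly in $q$, $\chi$ and $T$,
\[
N_d(T,H,\chi)\geq\left(\frac{1}{C(\theta)}-o(1)\right)\frac{H}{2\pi}\log\left(H\log^2Q\right).
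\]
\end{theorem}

Here $H$ may tend to infinity as slowly as we please. Since $\log(H\LL^2)=\theta\LL+2\ell\geq2\ell(1+\theta^2/3)$, comparison with \eqref{RvM} yields an averaged form of \eqref{GG mult}.

\begin{corollary}\label{corollary average}
As $H\to\infty$, uniformly in $q$, $\chi$ and $T$, the mean multiplicity of the zeros with $T<\gamma<T+H$ satisfies
\[
\frac{N(T,H,\chi)}{N_d(T,H,\chi)}\leq\left(\frac12+o(1)\right)\frac{\log Q}{\log\log Q}.
\]
\end{corollary}

When $H=(\log T)^b$ with $b>0$ fixed, Theorem~\ref{theorem main} exceeds the conditional bound \eqref{GG distinct} by the factor $1+b/2$. When $H$ is a power of $T$, it gives the following.

\begin{corollary}\label{corollary proportion}
Fix $0<\theta\leq1$. As $T\to\infty$,
\[
N_d(T,T^\theta)\geq\left(\frac{3\theta}{3+\theta^2}-o(1)\right)N(T,T^\theta).
\]
\end{corollary}

At most $\frac{\theta}{3}N(T,T^\theta)$ distinct zeros can have multiplicity above $3/\theta$. Hence a positive proportion of the zeros in every such interval have multiplicity at most $3/\theta$. For $\theta$ near $1$ the bounds coming from \eqref{three halves} are stronger than ours.

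The slowly growing range of Theorem~\ref{theorem main} depends on the next estimate, which also covers bounded and shrinking intervals. Define
\[
c(H)=\frac{4}{\pi^2}\sum_{m\ \odd}\frac{1}{m\sinh(m\pi/2H)},
\]
where, here and below, $m$ runs over the odd positive integers. The inequalities $0\leq1/y-1/\sinh y\leq\min(y,1/y)$ and $1/\sinh y\geq2e^{-y}$ show that
\begin{equation}\label{c bounds}
\frac H\pi-O(1)\leq c(H)\leq\frac H\pi,\qquad c(H)\geq\frac{8}{\pi^2}e^{-\pi/2H}.
\end{equation}

\begin{theorem}\label{theorem short}
If $Q$ is sufficiently large and $0<H\leq\log Q$, then
\[
N_d(T,H,\chi)\geq c(H)\,\ell-O\left(H\log\ell+\log^2\ell\right),
\]
where the implied constant is absolute.
\end{theorem}

For example, $c(1)=0.178\ldots$. Taking $H=A/\log\ell$ with $A>\pi/2$ fixed gives at least $(8/\pi^2-o(1))\ell^{1-\pi/2A}$ distinct zeros, which recovers the gap constant of Hall and Hayman. For $q=1$ and bounded $H$, Theorem~\ref{theorem short} may overlap with \cite{Hall, HH}. We have not compared the constants and claim no priority in that case. What we need from it is the uniformity in $H$ and $q$, together with $c(H)\sim H/\pi$.

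Our results concern averages only. Whether \eqref{GG mult} holds unconditionally for each individual zero remains open, and the zeros we count are not shown to lie on the critical line. The constant $1/2$ in Corollary~\ref{corollary average} is sharp in the analogous problem over function fields (Remark~\ref{remark sharp}). Automorphic $L$-functions are treated in \S\ref{section general}.

\section{Preliminaries and lemmas}

\subsection{The logarithmic derivative and the explicit formula}\label{subsection facts}
Write $s=\sigma+it$ and $f(s)=\frac{L'}{L}(s,\chi)$, and let $a\in\{0,1\}$ satisfy $\chi(-1)=(-1)^a$. The functional equation gives
\begin{equation}\label{FE}
f(s)+\ov{f(1-\ov s)}=-\kappa(s),
\end{equation}
where
\[
\kappa(s)=\log\frac q\pi+\frac12\frac{\Gamma'}{\Gamma}\left(\frac{s+a}{2}\right)+\frac12\frac{\Gamma'}{\Gamma}\left(\frac{1-s+a}{2}\right).
\]
By Stirling's formula, for $-\frac12\leq\sigma\leq\frac32$,
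\begin{equation}\label{Stirling}
\kappa(s)=\log q(|t|+3)+O\left(1+\frac1{|s|}+\frac1{|s-1|}\right),\qquad \kappa'(\tfrac12+it)\ll\frac{1}{1+|t|}.
\end{equation}
In the same strip,
\begin{equation}\label{partial fractions}
f(s)=\sum_{|\gamma-t|\leq1}\frac{1}{s-\rho}+O\left(\frac1{|s|}+\frac1{|s-1|}+\log q(|t|+3)\right),
\end{equation}
and the sum has $O(\log q(|t|+3))$ terms \cite[Chapters 10 and 12]{MV}. Sums over $\rho$ always include multiplicity. From the primes we use only the bounds
\begin{equation}\label{primes}
f(1+\eta+it)\ll\frac1\eta\quad(0<\eta\leq1),\qquad \sum_{n\leq x}\Lambda(n)^2\leq(1+o(1))x\log x.
\end{equation}

Write each non-trivial zero as $\rho=\frac12+iz_\rho$, so that $\Re z_\rho=\gamma$ and $|\Im z_\rho|<\frac12$. Let $\delta=1$ if $q=1$, and $\delta=0$ otherwise. We use Weil's explicit formula in the following form (see \cite[\S5.5]{IK} and \cite[Proposition 2.1]{RS}).

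\begin{theorem}[Weil]
Let $g\in C_c^\infty(\mathbb{R})$ and $h(z)=\int g(u)e^{izu}\md u$. Then
\begin{multline}\label{explicit formula}
\sum_\rho h(z_\rho)-\delta\left(h(\tfrac i2)+h(-\tfrac i2)\right)=\frac1{2\pi}\int_{-\infty}^\infty h(t)\kappa(\tfrac12+it)\md t\\
-\sum_{n=1}^\infty\frac{\Lambda(n)}{\sqrt n}\left(\chi(n)g(\log n)+\ov{\chi(n)}g(-\log n)\right).
\end{multline}
\end{theorem}

\subsection{Overview of the method}
Each of our two arguments works with an object that does not see multiplicities.

For Theorem~\ref{theorem short} this object is the set of poles of $f$. By \eqref{FE}, the function $\LL^{-2}f(s)\ov{f(1-\ov s)}$ is bounded below on the critical line. Just outside the critical strip it has size about $1/\LL$. Such a change forces it to have many poles. We count them with a test function whose Laplacian is negative exactly where we have the lower bound, and positive only where we have an upper bound. The use of \eqref{FE} in this way goes back to Levinson and Montgomery's study of the zeros of $\zeta'(s)$ \cite{LM}. Passing an estimate from the edge of the strip to its middle is also the basis of the gap theorems \cite{Lit, Sie, HH}.

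For longer intervals we use the rank of a kernel $\sum_\rho W(z_\rho)e^{iz_\rho(y-y')}$, where the weight $W$ selects the interval. Each distinct zero adds at most $1$ to the rank, wherever it lies. The trace and the Hilbert--Schmidt norm can be read from \eqref{explicit formula}. The idea of comparing these three quantities is due to Alp\"oge and Furman \cite{AF}, and the optimal window is that of Montgomery and Taylor \cite{Mon75}. In place of \eqref{three halves} we use the Cauchy--Schwarz inequality, which never becomes vacuous. We also let the primes run up to nearly $H\LL^2$, beyond the range where the diagonal terms dominate.

\subsection{Lemmas}
We first record the rank inequality.

\begin{lemma}\label{lemma rank}
Let $K(x,x')=\sum_{j=1}^na_j(x)b_j(x')$, where $a_j$ and $b_j$ are continuous on $[-\frac12,\frac12]$. Then
\[
\left|\int K(x,x)\md x\right|^2\leq n\iint|K(x,x')|^2\md x\md x'.
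\]
\end{lemma}

\begin{proof}
By the Gram--Schmidt process we may assume that the $a_j$ are orthonormal, without increasing $n$. The left-hand side is then at most $(\sum_j\|b_j\|_2)^2$, while the double integral equals $\sum_j\|b_j\|_2^2$.
\end{proof}

Next we construct the test function for Theorem~\ref{theorem short}. Let $\frac12<w<1$ and $0<r<1$, and let $R$ be the rectangle $|\sigma-\frac12|\leq w$, $T\leq t\leq T+H$. For $s=\frac12+x+i(T+u)\in R$ put
\[
\varphi(s)=\frac4\pi\sum_{m\ \odd}\frac{r^m}{m}\sin\left(\frac{m\pi u}{H}\right)\frac{\sinh(m\pi(w-|x|)/H)}{\sinh(m\pi w/H)},
\]
and put $\varphi=0$ outside $R$. This function is continuous and vanishes on $\partial R$. Set
\[
A=\frac8\pi\sum_{m\ \odd}\frac{r^m}{m\sinh(m\pi w/H)},\qquad B=\frac8\pi\sum_{m\ \odd}\frac{r^m}{m}\coth\frac{m\pi w}{H}.
\]
Since $0\leq\coth y-1/\sinh y\leq1$, we have
\begin{equation}\label{B minus A}
0\leq B-A\leq\frac8\pi\log\frac{1}{1-r}.
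\end{equation}

\begin{lemma}\label{lemma phi}
We have $0\leq\varphi\leq1$, and $\Delta\varphi=\mu-\nu$ as distributions. Here $\mu$ is a non-negative measure on $\partial R$, and $\nu$ is a non-negative measure on the segment $R\cap\{\sigma=\frac12\}$. Both have bounded density and total mass $2B$. Each vertical side of $R$ has $\mu$-mass $A$. On the horizontal sides the density of $\mu$ is at most $4/(H(1-r))$.
\end{lemma}

\begin{proof}
In each half of $R$ the function $\varphi$ is harmonic and smooth up to the boundary. On the middle segment it equals
\[
b(u)=\frac4\pi\sum_{m\ \odd}\frac{r^m}{m}\sin\frac{m\pi u}{H}=\frac2\pi\arctan\left(\frac{2r\sin(\pi u/H)}{1-r^2}\right).
\]
The function $b$ is concave on $[0,H]$ and takes values in $[0,1]$. Viewed as a function of $(x,u)$ it is superharmonic, so the maximum principle gives $0\leq\varphi\leq b(u)\leq1$ in each half.

The distribution $\Delta\varphi$ consists of the jumps of the normal derivative. On $\partial R$ its density is the inward normal derivative, which is non-negative because $\varphi\geq0$. This defines $\mu$. On the middle segment its density is $2\,\partial_x\varphi|_{x=0^+}$, which is non-positive because $\varphi\leq b(u)$ with equality at $x=0$. This defines $-\nu$.

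Differentiating term by term and using $\int_0^H\sin(m\pi u/H)\md u=2H/m\pi$, we find that $\nu$ has mass $2B$ and that each vertical side has mass $A$. The masses of $\mu$ and $\nu$ agree because $\varphi$ has compact support. Finally, $|\partial_u\varphi|\leq\frac4H\sum_mr^m$.
\end{proof}

The following is a version of Jensen's formula.

\begin{lemma}\label{lemma Jensen}
Let $G\not\equiv0$ be meromorphic on $\mathbb{C}$. Then
\[
2\pi\sum_{z}\varphi(z)\geq\int\log|G|\md\nu-\int\log|G|\md\mu,
\]
where $z$ runs over the poles of $G$, counted with multiplicity.
\end{lemma}

\begin{proof}
The potential $\frac1{2\pi}\int\log|s-z|\md(\mu-\nu)(s)$ is continuous in $z$, tends to $0$ at infinity, and has Laplacian $\mu-\nu$. By Liouville's theorem it equals $\varphi(z)$ for every $z$. Also, $\int U\md(\mu-\nu)=0$ for any function $U$ that is harmonic near $R$.

Near $R$ we can write $\log|G(s)|=U(s)+\sum_jn_j\log|s-z_j|$, where $U$ is harmonic, the sum is finite, and $n_j$ is the order of $G$ at $z_j$. Therefore
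\[
\int\log|G|\md(\nu-\mu)=-2\pi\sum_jn_j\varphi(z_j).
\]
Since $\varphi\geq0$, dropping the zeros of $G$ can only increase the right-hand side.
\end{proof}

\section{Intervals of length at most $\log Q$: Proof of Theorem~\ref{theorem short}}\label{section short}

If $H<1/\ell$, then $c(H)\ell<1$ by \eqref{c bounds}, and there is nothing to prove. Assume therefore that $1/\ell\leq H\leq\LL$. For $T\leq t\leq T+H$ we have $|t|+3\leq|T|+H+3\leq(|t|+3)(1+H)$, and hence
\begin{equation}\label{conductor}
\log q(|t|+3)=\LL+O(\ell).
\end{equation}

We apply Lemma~\ref{lemma Jensen} with
\[
w=\frac12+\frac1\ell,\qquad r=1-\frac1\ell,\qquad G(s)=\LL^{-2}f(s)\ov{f(1-\ov s)}.
\]
The map $\rho\mapsto1-\ov\rho$ permutes the non-trivial zeros. So in $R$ the function $G$ has a double pole at each distinct non-trivial zero, at most simple poles at $0$ and $1$, and no other poles. As $\varphi\leq1$ and $\varphi$ vanishes on $\partial R$, we obtain
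\begin{equation}\label{Jensen applied}
4\pi\left(N_d(T,H,\chi)+1\right)\geq\int\log|G|\md\nu-\int\log|G|\md\mu.
\end{equation}

\subsection{The critical line and the vertical sides}
On the critical line, \eqref{FE} says that $2\,\Re f=-\kappa$. By \eqref{Stirling} and \eqref{conductor},
\[
|G|=\frac{|f|^2}{\LL^2}\geq\frac{\kappa^2}{4\LL^2}\geq\frac15
\]
on the support of $\nu$. With \eqref{B minus A} this gives
\begin{equation}\label{middle}
\int\log|G|\md\nu\geq-2B\log5\geq-O(A+\log\ell).
\end{equation}

On the side $\sigma=1+1/\ell$ we have $f(s)\ll\ell$ by \eqref{primes}. Then $f(1-\ov s)\ll\LL$ by \eqref{FE} and \eqref{Stirling}, so $G(s)\ll\ell/\LL$. The same bound holds on the opposite side, since $|G(1-\ov s)|=|G(s)|$. Consequently
\begin{equation}\label{vertical}
\int_{\text{vertical sides}}\log|G|\md\mu\leq-2A\ell+O(A\log\ell).
\end{equation}

\subsection{The horizontal sides}
Let $t=T$ or $t=T+H$, and let $\mu_0$ be the restriction of $\mu$ to the corresponding side. By Lemma~\ref{lemma phi} and \eqref{B minus A}, $\mu_0$ has mass $O(\log\ell)$ and density at most $4\ell^2$. It is invariant under $\sigma\mapsto1-\sigma$, so
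\[
\int\log|G|\md\mu_0=2\int\log\frac{|f|}{\LL}\md\mu_0.
\]

Let $\beta_1,\ldots,\beta_J$ be the real parts of the zeros with $|\gamma-t|\leq1$, together with $\lceil\LL\rceil$ copies each of $0$ and $1$. Then $J\ll\LL$, and \eqref{partial fractions} gives
\[
f(\sigma+it)\ll Y(\sigma):=\sum_{j=1}^J\frac{1}{|\sigma-\beta_j|}.
\]
The function $Y$ is not integrable, so we use the exponent $p=1-1/\ell$. We have $Y^p\leq\sum_j|\sigma-\beta_j|^{-p}$ and $\int_{-2}^2|x|^{-p}\md x\leq4\ell$. It follows that
\[
\int Y^p\md\mu_0\ll Z,\qquad\text{where } Z=\LL\ell^3.
\]
The inequality $\log y\leq y$ gives $\log Y\leq p^{-1}(\log Z+Y^p/Z)$, and $p^{-1}\log Z=\ell+O(\log\ell)$. Thus $\int\log(Y/\LL)\md\mu_0\leq O(\log^2\ell)$, and so
\begin{equation}\label{horizontal}
\int_{\text{horizontal sides}}\log|G|\md\mu\leq O(\log^2\ell).
\end{equation}

\subsection{Conclusion}
Substituting \eqref{middle}--\eqref{horizontal} into \eqref{Jensen applied}, we find that
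\[
N_d(T,H,\chi)\geq\frac{A}{2\pi}\ell-O\left(A\log\ell+\log^2\ell\right).
\]
It remains to compare $A/2\pi$ with $c(H)$. Put $y_m=m\pi/2H$. We have $1-r^m\leq\min(1,m/\ell)$, and the derivative of $1/\sinh y$ is $O(y^{-2})$. Hence
\begin{align*}
0\leq c(H)-\frac{A}{2\pi}&\ll\sum_{m\ \odd}\frac{1-r^m}{m\sinh y_m}+\sum_{m\ \odd}\frac1m\left(\frac{1}{\sinh y_m}-\frac{1}{\sinh((1+2/\ell)y_m)}\right)\\
&\ll H\sum_{m\ \odd}\frac{\min(1,m/\ell)}{m^2}+\frac H\ell\ll\frac{H\log\ell}{\ell}.
\end{align*}
In particular $A\ll H$ by \eqref{c bounds}, and the theorem follows. \qed

\begin{remark}\label{remark sharp}
The limit $c(H)/H\to1/\pi$ cannot be raised by an argument that applies equally to function fields. Fix an odd prime $p$, and consider the quadratic character of $\mathbb{F}_p[x]$ modulo $D=x^{p^k}-x$. Its $L$-function is $\prod_j(1-\alpha_jp^{-s})$, where the $\alpha_j$ are, up to sign, the Frobenius eigenvalues of the curve $y^2=x^{p^k}-x$. Each $\alpha_j^k$ is, up to sign, a quadratic Gauss sum over $\mathbb{F}_{p^k}$, so all the $\alpha_j^{2k}$ are equal. There are therefore at most $2k$ distinct zeros in each period $H=2\pi/\log p$. On the other hand, $\frac H\pi\log\log|D|=2k+O(1)$.
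\end{remark}

\section{Intervals of unbounded length: Proof of Theorem~\ref{theorem main}}\label{section long}

Fix $0<\varepsilon<1/4$. Implied constants in this section may depend on $\varepsilon$, and $o(1)$ refers to $H\to\infty$. It suffices to prove that
\begin{equation}\label{goal}
N_d(T,H,\chi)\geq(1-o(1))\frac{H\lambda}{2\pi C(\theta)},\qquad\text{where}\quad\lambda=(1-2\varepsilon)\log(H\LL^2).
\end{equation}

If $H\leq\LL^\varepsilon$, then $\lambda\leq2\ell$, while Theorem~\ref{theorem short} and \eqref{c bounds} give $N_d(T,H,\chi)\geq(1-o(1))H\ell/\pi$. Since $C(\theta)\geq1$, this proves \eqref{goal}. From now on we assume that $H>\LL^\varepsilon$. Then $\LL$ and $e^\lambda$ are bounded by fixed powers of $H$.

\subsection{Localizing the explicit formula}
Fix a real even function $k\in C_c^\infty(-1,1)$ with $k(0)=1$, such that $\widehat k(z)=\int k(u)e^{izu}\md u$ is non-negative on $\mathbb{R}$. A normalized self-convolution will do. Put
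\[
U=H^{1-\varepsilon},\qquad D=H^{1-\varepsilon/2},\qquad W(z)=\frac{1}{2\pi U}\int_{T+D}^{T+H-D}\widehat k\left(\frac{z-\tau}{U}\right)\md\tau.
\]
On the real line we have $0\leq W\leq1$, $\int W=H-2D$ and $\int|W'|\leq2$. Moreover $W(z)=\int g(u)e^{izu}\md u$, where
\[
g(u)=\frac{k(Uu)}{2\pi}\int_{T+D}^{T+H-D}e^{-i\tau u}\md\tau.
\]
The function $g$ is supported in $[-1/U,1/U]$ and satisfies $g(-u)=\ov{g(u)}$. By Plancherel's theorem,
\begin{equation}\label{g norm}
\int|g(u)|^2\md u=\frac1{2\pi}\int W(t)^2\md t\leq\frac{H}{2\pi}.
\end{equation}

Suppose that $|\Im z|\leq\frac12$, and that $\Re z$ lies outside $(T,T+H)$, at distance $d\geq0$ from it. The function $\widehat k$ decays faster than any power in horizontal strips, and $(D+d)/U\geq H^{\varepsilon/2}(1+d/H)$. Hence, for every fixed $M$,
\begin{equation}\label{decay}
W(z),\ W'(z)\ll_M(H+d)^{-M}.
\end{equation}

Now define
\[
S(y)=\sum_{T<\gamma<T+H}W(z_\rho)e^{iz_\rho y}-\delta\left(W(\tfrac i2)e^{-y/2}+W(-\tfrac i2)e^{y/2}\right).
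\]
This is a linear combination of at most $N_d(T,H,\chi)+2$ exponentials. For $|y|\leq\lambda$ we apply \eqref{explicit formula} to the function $g(u-y)$, for which $h(z)=W(z)e^{izy}$. Since $|e^{iz_\rho y}|\leq e^{\lambda/2}$, the zeros outside the interval contribute $O(1)$ by \eqref{decay}. We get
\begin{equation}\label{S formula}
S(y)=I(y)-P(y)-\ov{P(-y)}+O(1)\qquad(|y|\leq\lambda),
\end{equation}
where
\[
I(y)=\frac1{2\pi}\int W(t)\kappa(\tfrac12+it)e^{ity}\md t,\qquad P(y)=\sum_n\frac{\Lambda(n)\chi(n)}{\sqrt n}g(\log n-y).
\]
Once $H$ is large, $P(y)=0$ for $y\leq\frac12$.

By \eqref{Stirling}, we have $|\kappa(\frac12+it)|\leq(1+o(1))\LL$ throughout $(T,T+H)$. We also have $\kappa(\frac12+it)=(1+o(1))\LL$ there, except possibly when $|t|<H/\log H$. Using \eqref{decay} outside the interval, and Plancherel's theorem, we obtain
\begin{equation}\label{I main}
I(0)=(1+o(1))\frac{H\LL}{2\pi},\qquad\int|I(y)|^2\md y\leq(1+o(1))\frac{H\LL^2}{2\pi}.
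\end{equation}
Integrating by parts and using \eqref{Stirling} again gives
\begin{equation}\label{I tail}
|yI(y)|\ll\LL+\int\frac{W(t)}{1+|t|}\md t\ll\LL+\log H\ll\LL.
\end{equation}

\subsection{The kernel}
Let $v(x)$ be the multiple of $\cos(\sqrt2\,\theta x)$ that has integral $1$ over $[-\frac12,\frac12]$, extended by zero outside this interval. Let $V=v*v$. The function $V$ is even, non-negative, Lipschitz and supported in $[-1,1]$, with bounds uniform in $\theta$. It is non-increasing on $[0,1]$, because $v$ is even and non-increasing on $[0,\infty)$.

On $[-\frac12,\frac12]$ the function $v(x)+\theta^2\int|x-x'|v(x')\md x'$ is even and has second derivative $v''+2\theta^2v=0$. It is therefore constant, and its value at $x=\frac12$ is $v(\frac12)+\theta^2/2=C(\theta)$. Multiplying by $v(x)$ and integrating gives
\begin{equation}\label{MT}
V(0)+2\theta^2\int_0^1xV(x)\md x=C(\theta).
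\end{equation}

We apply Lemma~\ref{lemma rank} to
\[
K(x,x')=\sqrt{v(x)v(x')}\,S(\lambda(x-x')).
\]
Each exponential in $S$ contributes a single product $a_j(x)b_j(x')$. Hence
\begin{equation}\label{rank applied}
|S(0)|^2\leq\frac{N_d(T,H,\chi)+2}{\lambda}\int_{-\lambda}^{\lambda}V\left(\frac y\lambda\right)|S(y)|^2\md y.
\end{equation}

\subsection{The sum over primes}
If $g(\log n-y)$ and $g(\log n'-y)$ are both non-zero, then $|n'-n|\leq3n/U$. So whenever the term $n$ occurs in $P(y)$, that sum has at most $1+6n/U$ non-zero terms. By the Cauchy--Schwarz inequality,
\[
|P(y)|^2\leq\sum_n\frac{\Lambda(n)^2}{n}\left(1+\frac{6n}{U}\right)|g(\log n-y)|^2.
\]
Integrating against $V(y/\lambda)$ and using \eqref{g norm}, we find that
\[
\int V\left(\frac y\lambda\right)|P(y)|^2\md y\leq\frac{H}{2\pi}\sum_n\frac{\Lambda(n)^2}{n}V\left(\frac{\log n}{\lambda}\right)+O\Bigg(\frac HU\sum_{n\leq2e^\lambda}\Lambda(n)^2\Bigg).
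\]

By \eqref{primes}, the error term is
\[
\ll\frac{H\lambda e^\lambda}{U}=\lambda H^{1-\varepsilon}\LL^{2-4\varepsilon}=o(H\LL^2),
\]
since $\lambda\ll\log H$. In the main term, the weight $V(\log n/\lambda)/n$ is non-increasing in $n$. Partial summation from \eqref{primes} therefore bounds the sum by $(1+o(1))\lambda^2\int_0^1xV(x)\md x$. Finally, $\lambda\leq\theta\LL+2\ell$. Altogether,
\begin{equation}\label{P norm}
\int V\left(\frac y\lambda\right)|P(y)|^2\md y\leq\frac{H\LL^2}{2\pi}\left(\theta^2\int_0^1xV(x)\md x+o(1)\right).
\end{equation}

\subsection{Conclusion}
We split the integral in \eqref{rank applied} at $|y|=\frac12$. For $|y|\leq\frac12$, \eqref{S formula} reads $S(y)=I(y)+O(1)$. By \eqref{I main}, this range contributes at most $(V(0)+o(1))H\LL^2/2\pi$.

For $\frac12<y\leq\lambda$ we have $S(y)=-P(y)+O(\LL/y+1)$ by \eqref{I tail}. The error has $L^2$-norm $O(\LL)=o(\sqrt H\LL)$ on this range, so \eqref{P norm} also bounds the contribution of $S$ there. The range $-\lambda\leq y<-\frac12$ is handled in the same way. In view of \eqref{MT},
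\[
\int_{-\lambda}^{\lambda}V\left(\frac y\lambda\right)|S(y)|^2\md y\leq(C(\theta)+o(1))\frac{H\LL^2}{2\pi}.
\]
On the other hand, $S(0)=(1+o(1))H\LL/2\pi$ by \eqref{S formula} and \eqref{I main}. Substituting these two estimates into \eqref{rank applied} gives \eqref{goal}. Letting $\varepsilon\to0$ completes the proof. \qed

\section{Extensions of Theorems~\ref{theorem main} and \ref{theorem short} to automorphic $L$-functions}\label{section general}

Fix a unitary cuspidal automorphic representation $\Pi$ of $\mathrm{GL}_k$ over $\mathbb{Q}$, with $k\geq2$. Let $N_d(T,H,\Pi)$ be the number of distinct non-trivial zeros of $L(s,\Pi)$ with $T<\gamma<T+H$. Neither the Riemann hypothesis nor the Ramanujan conjecture is assumed for $L(s,\Pi)$.

\begin{theorem}\label{theorem general}
Let $T\to\infty$. For fixed $H>0$,
\[
N_d(T,H,\Pi)\geq(c(H)-o(1))\log\log T.
\]
If $H\to\infty$ and $H\leq T$, then, with $\theta=\log H/(k\log T)$,
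\[
N_d(T,H,\Pi)\geq\left(\frac1{C(\theta)}-o(1)\right)\frac{H}{2\pi}\log\left(H\log^2T\right).
\]
\end{theorem}

\begin{proof}
Sections~\ref{section short} and \ref{section long} use nothing about $L(s,\chi)$ beyond the facts in \S\ref{subsection facts}. We check their analogues with $\LL=k\log T$, allowing constants to depend on $\Pi$. Write
\[
f(s)=\frac{L'}{L}(s,\Pi)=-\sum_n\frac{\Lambda(n)a(n)}{n^s}.
\]

Let $q_\Pi$ be the conductor of $\Pi$, let $\mu_1,\ldots,\mu_k$ be its archimedean parameters, and put $\Gamma_{\mathbb{R}}(s)=\pi^{-s/2}\Gamma(s/2)$. The functional equation gives \eqref{FE} with
\[
\kappa(s)=\log q_\Pi+\sum_{j=1}^k\left(\frac{\Gamma_{\mathbb{R}}'}{\Gamma_{\mathbb{R}}}(s+\mu_j)+\frac{\Gamma_{\mathbb{R}}'}{\Gamma_{\mathbb{R}}}(1-s+\ov{\mu_j})\right).
\]
One has $\Re\mu_j>-\frac12$ \cite[\S2]{RS}. So \eqref{Stirling} holds with main term $k\log(|t|+3)$, both on the whole critical line and throughout the strip for large $|t|$. The analogue of \eqref{partial fractions} for large $|t|$, and the accompanying bound for the number of zeros, follow from \cite[Proposition 5.7]{IK}. Formula \eqref{explicit formula} holds with $\delta=0$ and with $a(n)$ in place of $\chi(n)$ \cite[Proposition 2.1]{RS}.

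The Rankin--Selberg function $L(s,\Pi\times\widetilde\Pi)$ has a simple pole at $s=1$, and has no other pole and no zero on the line $\sigma=1$ (see \cite{Sha} and \cite[\S2]{RS}). The Wiener--Ikehara theorem then gives
\[
\sum_{n\leq x}\Lambda(n)|a(n)|^2\sim x.
\]
The finitely many ramified primes contribute $o(x)$ to this sum, because their local parameters have modulus less than $\sqrt p$. It follows that
\[
\sum_{n\leq x}\Lambda(n)^2|a(n)|^2\leq(1+o(1))x\log x.
\]
By the Cauchy--Schwarz inequality we also have $\sum_{n\leq x}\Lambda(n)|a(n)|\ll x$, so $f(1+\eta+it)\ll1/\eta$. These two bounds replace \eqref{primes}.

Both proofs now apply with $\Lambda(n)^2$ replaced by $\Lambda(n)^2|a(n)|^2$. Since $\log\LL=\log\log T+O(1)$, the stated estimates follow.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AF} L. Alp\"oge and R. Furman, \emph{More than two thirds of the zeta zeros are simple and on the critical line}, arXiv:2608.13637.

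\bibitem{BGST} S. A. C. Baluyot, D. A. Goldston, A. I. Suriajaya and C. L. Turnage-Butterbaugh, \emph{An unconditional Montgomery theorem for pair correlation of zeros of the Riemann zeta-function}, Acta Arith. 214 (2024), 357--376.

\bibitem{CCM} E. Carneiro, V. Chandee and M. B. Milinovich, \emph{A note on the zeros of zeta and $L$-functions}, Math. Z. 281 (2015), 315--332.

\bibitem{GG} D. A. Goldston and S. M. Gonek, \emph{A note on $S(t)$ and the zeros of the Riemann zeta-function}, Bull. Lond. Math. Soc. 39 (2007), 482--486.

\bibitem{Hall} R. R. Hall, \emph{On the zeros of the Riemann zeta-function}, J. London Math. Soc. (2) 59 (1999), 65--75.

\bibitem{HH} R. R. Hall and W. K. Hayman, \emph{Hyperbolic distance and distinct zeros of the Riemann zeta-function in small regions}, J. Reine Angew. Math. 526 (2000), 35--59.

\bibitem{Ivic} A. Ivi\'c, \emph{On the multiplicities of zeros of $\zeta(s)$ and its values over short intervals}, J. Number Theory 185 (2018), 65--79.

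\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc. Colloq. Publ. 53, 2004.

\bibitem{Kar84} A. A. Karatsuba, \emph{On the zeros of the function $\zeta(s)$ on short intervals of the critical line}, Izv. Akad. Nauk SSSR Ser. Mat. 48 (1984), 569--584.

\bibitem{Kar06} A. A. Karatsuba, \emph{Zero multiplicity and lower bound estimates of $|\zeta(s)|$}, Funct. Approx. Comment. Math. 35 (2006), 195--207.

\bibitem{Lam} Y. Lamzouri, \emph{A new proof that more than $2/3$ of the zeros of the Riemann zeta function are simple and on the critical line}, arXiv:2609.02882.

\bibitem{LM} N. Levinson and H. L. Montgomery, \emph{Zeros of the derivatives of the Riemann zeta-function}, Acta Math. 133 (1974), 49--65.

\bibitem{Lit} J. E. Littlewood, \emph{Two notes on the Riemann zeta-function}, Proc. Cambridge Philos. Soc. 22 (1924), 234--242.

\bibitem{Mon73} H. L. Montgomery, \emph{The pair correlation of zeros of the zeta function}, Proc. Sympos. Pure Math. 24 (1973), 181--193.

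\bibitem{Mon75} H. L. Montgomery, \emph{Distribution of the zeros of the Riemann zeta function}, Proc. Internat. Congr. Math. (Vancouver, 1974), Vol. 1, 379--381.

\bibitem{MV} H. L. Montgomery and R. C. Vaughan, \emph{Multiplicative Number Theory I: Classical Theory}, Cambridge Univ. Press, 2007.

\bibitem{RS} Z. Rudnick and P. Sarnak, \emph{Zeros of principal $L$-functions and random matrix theory}, Duke Math. J. 81 (1996), 269--322.

\bibitem{Sel} A. Selberg, \emph{On the zeros of Riemann's zeta-function}, Skr. Norske Vid. Akad. Oslo I (1942), no. 10.

\bibitem{Sha} F. Shahidi, \emph{On certain $L$-functions}, Amer. J. Math. 103 (1981), 297--355.

\bibitem{Sie} C. L. Siegel, \emph{On the zeros of the Dirichlet $L$-functions}, Ann. of Math. (2) 46 (1945), 409--422.

\bibitem{Wang} B. Wang, \emph{Simple critical zeros and distinct zeros of the Riemann zeta function in short intervals}, arXiv:2609.07918.

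\bibitem{Zhao} T. Zhao, \emph{Upper bounds on gaps between zeros of $L$-functions}, arXiv:2511.13898.

\end{thebibliography}

\end{document}
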